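\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\pf}{\mathfrak{p}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ord}{ord}
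\DeclareMathOperator{\disc}{disc}

\begin{document}

\title{Arithmetic of elliptic surfaces with prime conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the number of elliptic curves over $\Fb_q(t)$ with prime conductor and discriminant degree $12n$ is asymptotic to $q^{10n+1}/6n$, with a power saving, for all but finitely many $q$. The fields covered include all large prime fields and every finite field of characteristic $2$ or $3$. The root numbers of these curves are equidistributed for odd $q$. For even $q$, the root number of a curve with prime discriminant depends only on $q$ and $n$, and its $2$-Selmer group is the radical of an explicit alternating form. We deduce, for every even $q$, that the first two moments of the size of this group tend to the Poonen--Rains values $3$ and $15$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

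An elliptic curve $E$ over $K=\Fb_q(t)$ is the generic fiber of an elliptic surface over $\Pb^1$. It has \emph{height} $n$ if its minimal discriminant $\Delta$ has degree $12n$. It has \emph{prime conductor} if it is semistable and has exactly one place of bad reduction, the place at infinity being counted like any other.

Han and Park \cite{HP} count all semistable curves of height $n$, and compare their answer with the heuristic of Brumer and McGuinness \cite{BM} over $\Qb$. That heuristic arose in a study of curves of prime conductor, of their root numbers and of their ranks. Over $\Qb$ it is not known that infinitely many such curves exist. Our goal is to count them over $\Fb_q(t)$, with $q$ fixed and $n\to\infty$, and to study their root numbers and ranks.

Let $p$ be the characteristic of $\Fb_q$. Write $\Pc_n$ for the set of $K$-isomorphism classes of elliptic curves of height $n$ and prime conductor. Write $\Pc_n^*\subset\Pc_n$ for the subset on which $\Delta$ itself is prime. Its complement is negligible (Lemma~\ref{lem:powers}).

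\begin{thm}[Count of curves of prime conductor]\label{thm:count}
There is an absolute constant $q_0$ such that, if $p\in\{2,3\}$ or $q\ge q_0$, then
\[
|\Pc_n|=\frac{q^{10n+1}}{6n}+O\bigl(q^{(10-\frac1{500})n}\bigr).
\]
For $p=3$ the error is $O(q^{9n})$. For $p=2$ we have more precisely
\[
|\Pc_n|=\frac{q^{10n+1}-q^{9n}}{6n}+O\bigl(q^{15n/2}\bigr).
\]
\end{thm}

One expects each value of the root number $w(E)$ to occur half of the time. We find that this depends on the characteristic.

\begin{thm}[Root numbers]\label{thm:root}
\leavevmode
\begin{enumerate}
\item If $q$ is odd, and $p=3$ or $q\ge q_0$, then $\sum_{E\in\Pc_n}w(E)=O\bigl(q^{(10-\frac1{500})n}\bigr)$.
\item If $q=2^f$, then $w(E)=(-1)^{fn+1}$ for every $E\in\Pc_n^*$. If $f$ is even, then every elliptic curve over $\Fb_q(t)$ of prime conductor has root number $-1$.
\end{enumerate}
\end{thm}

Despite this bias, the first two moments of the $2$-Selmer group in characteristic $2$ are the ones predicted for all curves by Poonen and Rains \cite{PR}. Here $\Sel_2(E)\subset H^1(K,E[2])$ is defined with flat cohomology.

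\begin{thm}[Moments of $2$-Selmer groups]\label{thm:selmer}
For every even $q$,
\begin{align*}
\frac1{|\Pc_n^*|}\sum_{E\in\Pc_n^*}|\Sel_2(E)|&=3-q^{-n}+O(nq^{-3n/2}),\\
\frac1{|\Pc_n^*|}\sum_{E\in\Pc_n^*}|\Sel_2(E)|^2&=15+O(nq^{-n/2}).
\end{align*}
\end{thm}

\begin{cor}[Ranks]\label{cor:rank}
Let $q=2^f$. The average rank over $\Pc_n$ is at most $\frac43+o(1)$. If $fn$ is odd, a proportion at least $\frac13-o(1)$ of $\Pc_n$ has rank $0$ and satisfies the Birch and Swinnerton-Dyer conjecture. If $fn$ is even, a proportion at least $\frac56-o(1)$ has rank at most $1$.
\end{cor}

For $p\ge5$, Theorem~\ref{thm:count} counts primes of the form $B^2-A^3$. Over the integers, Merikoski \cite{Mer} counts primes of the form $ax^2+by^3$ assuming a conjecture on Hecke eigenvalues. He notes that the twist needed for root numbers is hard to accommodate even under that conjecture. The closest work over function fields is the quadratic Bateman--Horn theorem of Sawin and Shusterman \cite{SS}. It requires $p$ odd and $q>2^{10}3^2e^2p^4$, which excludes prime fields and small fields. Biased root numbers in positive characteristic were found in other families by Conrad, Conrad and Helfgott \cite{CCH}.

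For the family of all curves, Selmer averages are studied in \cite{dJ,BS,HLN,BSW}. Over $\Qb$, the second moment of $|\Sel_2|$ is shown to be at most $15$ in \cite{BSS}. All moments are found in \cite{FLR} when $q\to\infty$ first. None of these averages controls the curves of prime conductor, which have density zero as $n\to\infty$.

We use two methods. For $p\le3$, once the Hasse invariant is fixed, $\Delta$ runs over a union of full arithmetic progressions. For $p=2$ the Selmer group is moreover governed by the Frobenius element of $\Delta$ in fields depending only on the Hasse invariant. Weil's Riemann hypothesis then applies for every $q$. Our descent uses the maps of Kramer \cite{Kra}, in the differential form due to Voloch \cite{Vol}. The resulting pairing is an analogue of the R\'edei and Cassels--Tate pairings.

For $p\ge5$ we split a convolution identity as in \cite{SS}, and treat small divisors by Poisson summation as in \cite{Mer}. For large divisors and for root numbers we prove that cohomology vanishes, by restricting to a linear space of very singular discriminants. The use of exterior powers and of Katz's Betti number bounds follows Sawin \cite{Saw}. We leave open finitely many $q$ of characteristic at least $5$, and we prove no Selmer statement for odd $q$.

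\section{Semistable elliptic surfaces and their discriminants}\label{sec:disc}

In this section we fix notation and describe the discriminants that occur when $p\le3$. Implied constants may depend on $q$ and on an arbitrary $\varepsilon>0$, unless they are called absolute.

Let $H_d$ be the space of binary forms of degree $d$ over $\Fb_q$. We identify it with the polynomials of degree at most $d$. A curve of height $n\ge1$ has a minimal equation
\begin{equation}\label{eq:weier}
Y^2+a_1XY+a_3Y=X^3+a_2X^2+a_4X+a_6,\qquad a_i\in H_{in},
\end{equation}
with $\Delta\in H_{12n}$. The equation is unique up to the usual substitutions \cite[III.1]{Sil}, which are parametrized by $\Fb_q^\times\times H_{2n}\times H_n\times H_{3n}$. A semistable curve of positive height has nonconstant $j$, so its stabilizer has order $2$. An equation with irreducible $\Delta$ is minimal and defines an element of $\Pc_n^*$. The root number of a curve of prime conductor is $-1$ if its bad fiber is split, and $+1$ otherwise.

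For $p=2$ we have $c_4=a_1^4$ and
\begin{equation}\label{eq:disc2}
\Delta=a_3^4+a_1^3a_3^3+a_1^4b_8,\qquad b_8=a_1^2a_6+a_1a_3a_4+a_2a_3^2+a_4^2 .
\end{equation}
For $p=3$ we take $a_1=a_3=0$, which leaves the substitutions $\Fb_q^\times\times H_{2n}$. Then $c_4=a_2^2$ and $\Delta=a_2^2a_4^2-a_4^3-a_2^3a_6$.

\begin{defn}
Let $p\le3$, and let $h\in H_{(p-1)n}$ be nonzero with divisor $D$. Put $\mf=4D$ if $p=2$ and $\mf=3D$ if $p=3$. Let $\Tc$ be the set of nowhere vanishing sections of $\Oc(12n)|_{\mf}$. Define $S(h)\subset\Tc$ to be the set of restrictions of the forms
\[
a^4+h^3a^3\quad(p=2,\ a\in H_{3n}),\qquad h^2a^2-a^3\quad(p=3,\ a\in H_{4n}),
\]
where $a$ is prime to $h$.
\end{defn}

\begin{prop}\label{prop:AP}
Let $p\le3$. An element of $S(h)$ determines, and is determined by, $a|_D$. Hence $|S(h)|\le q^{(p-1)n}$, and $|S(h)|/|\Tc|$ equals $q^{-3n}$ for $p=2$ and $q^{-4n}$ for $p=3$. If $\Sigma\subset H_{12n}$ is stable under $\Fb_q^\times$, then the number of isomorphism classes of semistable curves of height $n$ with $\Delta\in\Sigma$ is
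\[
\frac2{q-1}\,\bigl|\{(h,\Delta):h\ne0,\ \Delta\in\Sigma,\ \Delta|_{\mf}\in S(h)\}\bigr| .
\]
\end{prop}

\begin{proof}
Each expression depends only on $a|_D$. Suppose that $a-a'$ has order $r$ at a point where $h$ has order $m>r$. Then the two expressions differ by an element of order exactly $4r<4m$ for $p=2$, and exactly $3r<3m$ for $p=3$. This proves the first assertions.

Let $p=2$. Equation \eqref{eq:weier} is minimal and semistable exactly when $a_1$ and $a_3$ are coprime. Fix $a_1=h$ and $\Delta$ with $\Delta|_\mf\in S(h)$. There are $q^{2n+1}$ choices of $a_3$, and each determines $b_8$. The map $(a_2,a_6)\mapsto a_3^2a_2+a_1^2a_6$ has a one-dimensional kernel, so it is onto $H_{8n}$. Thus each of the $q^{4n+1}$ choices of $a_4$ allows $q$ choices of $(a_2,a_6)$. Every pair $(h,\Delta)$ therefore comes from exactly $q^{6n+3}$ equations, while every curve has $(q-1)q^{6n+3}/2$ equations.

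For $p=3$ take $a_2=h$. There are $q^{2n+1}$ choices of $a_4$, and each determines $a_6$. Every curve has $(q-1)q^{2n+1}/2$ equations.
\end{proof}

For $p\ge5$ we use $y^2=x^3-3Ax+2B$ with $(A,B)\in H_{4n}\times H_{6n}$, and we put $\Delta=B^2-A^3$. Each semistable curve has $(q-1)/2$ such equations.

\begin{lem}\label{lem:powers}
The size of $\Pc_n\setminus\Pc_n^*$ is $O(q^{7n})$ for $p=2$ and $O(q^{8n})$ otherwise. For $p\ge5$ there are $O(q^{8n})$ pairs $(A,B)$ for which $\Delta$ is a constant times a proper power of a prime.
\end{lem}

\begin{proof}
There are $O(q^{6n})$ forms $cP^m\in H_{12n}$ with $m\ge2$. For $p\le3$ apply Proposition~\ref{prop:AP}. Let $p\ge5$. There are $O(q^{4n})$ such forms with $m\ge3$, and $(A,\Delta)$ determines $\pm B$. If $m=2$ and $A\ne0$, then $B+\sqrt c\,P$ divides $A^3$ over $\Fb_{q^2}$, which leaves $O(q^{\varepsilon n})$ choices for each $A$. Finally, $O(q^{6n})$ pairs have $A=0$.
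\end{proof}

\section{Point count in characteristics $2$ and $3$}\label{sec:small}

In this section we prove Theorems~\ref{thm:count} and~\ref{thm:root} for $p\le3$. The analytic input is the following consequence of Weil's theorem. Its second part will be used in Section~\ref{sec:selmer}.

\begin{lem}\label{lem:weil}
Let $\varphi:\Tc\to\mathbb C$, and put $\|\varphi\|^2=\sum_{\Tc}|\varphi|^2$. Let $\Delta$ run over the irreducible elements of $H_{12n}$.
\begin{enumerate}
\item We have
\[
\sum_\Delta\varphi(\Delta)=\frac{(q-1)q^{12n}}{12n}\cdot\frac1{|\Tc|}\sum_{\Tc}\varphi+O(q^{6n}\|\varphi\|).
\]
\item Let $R$ be an Artin representation of $\Gal(K^s/K)$ of dimension at most $4$, unramified outside $\mf$, with conductor of degree $O(n)$. If some commutator acts on $R$ by $-1$, then
\[
\sum_\Delta\varphi(\Delta)\tr R(\Frob_\Delta)=O(q^{6n}\|\varphi\|).
\]
\end{enumerate}
\end{lem}

\begin{proof}
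Identify $\Tc$ with $\Oc_\mf^\times$ by dividing by a fixed form prime to $\mf$. Write $\varphi=\sum_\eta c_\eta\eta$ in terms of characters. The Cauchy--Schwarz inequality and Parseval's identity give $\sum|c_\eta|\le\|\varphi\|$. A character that is nontrivial on $\Fb_q^\times$ contributes zero. The others are characters of the degree zero ray class group $\Oc_\mf^\times/\Fb_q^\times$. They extend to Galois characters of finite order, which are geometrically nontrivial when $\eta\neq1$.

Consider an Artin representation of bounded dimension, with conductor of degree $O(n)$ and with no geometric invariants. By Weil's Riemann hypothesis, the sum of its Frobenius traces over the places of degree $12n$ is $O(q^{6n})$. Together with the prime polynomial theorem this proves (1). The Galois group acts on the geometric invariants of $R\otimes\eta$ through an abelian quotient. So these invariants vanish in the situation of (2), and (2) follows.
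\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count} for $p\le3$]
Apply Lemma~\ref{lem:weil}(1) to the indicator function of $S(h)$, and sum over $h$. By Proposition~\ref{prop:AP},
\[
|\Pc_n^*|=
\begin{cases}
(q^{n+1}-1)\,q^{9n}/6n+O(q^{n+6n+n/2}),&p=2,\\
(q^{2n+1}-1)\,q^{8n}/6n+O(q^{2n+6n+n}),&p=3.
\end{cases}
\]
Lemma~\ref{lem:powers} finishes the proof.
\end{proof}

For odd $q$, let $\chi$ be the quadratic character of $\Fb_q$. We write $\Res$ for the resultant of two binary forms.

\begin{proof}[Proof of Theorem~\ref{thm:root} for $p=3$]
Let $E\in\Pc_n^*$. The tangent slopes at the node are the square roots of $a_2$. All degrees being even, we get
\[
w(E)=-\chi(\Res(\Delta,a_2))=-\chi(\Res(a_2,-a_4^3))=-\chi(\Res(a_2,a_4)).
\]
This is a function on $S(a_2)$. Its sum is zero unless every multiplicity in $D$ is even. There are $O(q^n)$ exceptional forms $a_2$, and each contributes $O(q^{8n})$. Lemma~\ref{lem:weil}(1) bounds the total contribution of the others by $O(q^{9n})$. Now use Lemma~\ref{lem:powers}.
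\end{proof}

Let $p=2$ and let $E$ be semistable. The substitution
\begin{equation}\label{eq:subst}
x=\frac{a_1X+a_3}{a_1^3},\qquad y=\frac{a_1^3Y+a_1^2a_4+a_3^2}{a_1^6}
\end{equation}
transforms \eqref{eq:weier} into
\[
y^2+xy=x^3+\alpha x^2+\beta,\qquad \alpha=\frac{a_1a_2+a_3}{a_1^3},\quad\beta=\frac{\Delta}{a_1^{12}} .
\]
Put $\theta=\dlog\beta$. In local computations we trivialize $\Oc(n)$ and write $\Omega$ for the regular differentials. At a zero of $a_1$, formula \eqref{eq:disc2} gives
\begin{equation}\label{eq:theta}
\theta\equiv a_1^2\,da_1/a_3\pmod{a_1^3\Omega}.
\end{equation}
We write $\res_D$ for the sum of the residues at the geometric points of $D$.

\begin{proof}[Proof of Theorem~\ref{thm:root} for $p=2$]
Let $\Delta=cP^m$, first with $m$ odd, and let $\Fb_P$ be the residue field of $P$. The only pole of $\theta$ is $P$, and it is simple with residue $1$. The residue theorem and \eqref{eq:theta} give
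\[
\Tr_{\Fb_P/\Fb_q}\alpha(P)=\res_D(\alpha\theta)=\res_D(da_1/a_1)=n .
\]
The tangent cone at the node is $y^2+xy+\alpha x^2$. So the fiber is split exactly when the absolute trace of $\alpha(P)$, which is $fn$, vanishes in $\Fb_2$. Hence $w(E)=(-1)^{fn+1}$.

If $m$ is even, then $\beta$ is a square, and $E$ is the Frobenius twist of the curve with parameters $(\alpha,\sqrt\beta)$. That curve has the same conductor and root number, and has exponent $m/2$. The last assertion follows by induction on $m$.
\end{proof}

\section{$2$-Selmer groups in characteristic $2$}\label{sec:selmer}

In this section $q=2^f$ and $E\in\Pc_n^*$ has bad place $P$. We express $\Sel_2(E)$ as the radical of an alternating form, and then prove Theorem~\ref{thm:selmer}.

Put $\wp z=z^2+z$ and $\gamma=a_1^3/a_3$, and define
\[
L_1=H^0(\Pb^1,\Oc(D)),\qquad L_2=H^0(\Pb^1,\Oc(2D)),\qquad \Uc=L_2/\wp L_1 .
\]
The space $\Uc$ has dimension $N=fn+1$ over $\Fb_2$, and it injects into $K/\wp K$. For $u\in L_2$, the only pole of $u\theta$ is $P$, by \eqref{eq:theta}. Hence
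\begin{equation}\label{eq:split}
\Tr_{\Fb_P/\Fb_q}u(P)=0 ,
\end{equation}
and there is $\rho_u\in\Fb_P$ with $\wp\rho_u=u(P)$. For $u,v\in L_2$ we set
\begin{equation}\label{eq:pairing}
\langle u,v\rangle=\Tr_{\Fb_q/\Fb_2}\Bigl(\Tr_{\Fb_P/\Fb_q}\bigl(v(P)\rho_u\bigr)+\res_D(\gamma v\,du)\Bigr).
\end{equation}
By \eqref{eq:split}, this is independent of the choice of $\rho_u$ and is biadditive.

\begin{prop}\label{prop:redei}
The pairing \eqref{eq:pairing} induces an alternating form on $\Uc$, whose radical is isomorphic to $\Sel_2(E)$.
\end{prop}

Before the proof we recall the descent of \cite{Kra,Vol}. Let $F$ be a separable algebraic extension of $K$ or of a completion of $K$. Let $\mathcal C$ be the Cartier operator on $\Omega_F$. Its fixed elements are the forms $\dlog c$ with $c\in F^\times$. Define
\[
Z(F)=\{(u,\omega)\in F\times\Omega_F:\ \mathcal C\omega+\omega=\mathcal C(u\theta)\},\qquad\partial z=(\wp z,z\theta)\in Z(F).
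\]

\begin{lem}\label{lem:descent}
There is an isomorphism $H^1(F,E[2])\cong Z(F)/\partial F$, natural in $F$. It sends the Kummer class of a point $(x,y)$ to the pair $(u,\omega)$ with
\begin{equation}\label{eq:kummer}
u=x+\alpha,\qquad\beta\omega=(x+y)(dy+x\,du)+xu\,dx .
\end{equation}
\end{lem}

\begin{proof}
As $\beta$ is not a square, $E[2](F^s)=0$. The Hochschild--Serre sequence therefore identifies $H^1(F,E[2])$ with the Galois invariants of $E(F^s)/2E(F^s)$.

Factor $[2]$ as the Frobenius $E\to E^{(2)}$ followed by the separable isogeny $V$, whose kernel is generated by $(0,\beta)$. The abscissa induces an isomorphism from the cokernel of Frobenius on $F^s$-points to $F^{s\times}/F^{s\times2}$, and this isomorphism sends $(0,\beta)$ to $\beta$ \cite{Kra}. By the duplication formula, the preimages of $(x,y)$ under $V$ have abscissae $y+x\lambda$, where $\wp\lambda=x+\alpha$. So $(x,y)\mapsto\dlog(y+x\lambda)$ induces
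\[
E(F^s)/2E(F^s)\cong\dlog(F^{s\times})/\Fb_2\theta .
\]

By Artin--Schreier theory, an invariant class on the right is represented by $\omega+\lambda\theta$ with $\omega\in\Omega_F$ and $u=\wp\lambda\in F$. We have $\mathcal C(\lambda\theta)=\mathcal C((\lambda^2+u)\theta)=\lambda\theta+\mathcal C(u\theta)$. Thus $\omega+\lambda\theta$ is logarithmic exactly when $(u,\omega)\in Z(F)$. It lies in $\Fb_2\theta$ exactly when $(u,\omega)\in\partial F$. Finally, \eqref{eq:kummer} results from expanding
\[
\beta\dlog(y+x\lambda)=(y+x+x\lambda)(dy+x\,du+\lambda\,dx).\qedhere
\]
\end{proof}

For a place $\pf$, let $F$ be the maximal unramified extension of $K_\pf$, with valuation ring $\Oc$. Let $W_\pf\subset Z(F)$ be the subgroup defined by
\[
a_1^2u\in\Oc,\qquad\Delta\omega\in\Omega,\qquad\text{and}\quad\omega\equiv\gamma\,du\pmod{a_1^2\Omega}\ \text{ if }\pf\mid a_1 .
\]
By \eqref{eq:theta}, we have $\partial z\in W_\pf$ if and only if $a_1z\in\Oc$.

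\begin{lem}\label{lem:local}
A class in $H^1(K_\pf,E[2])$ comes from $E(K_\pf)$ if and only if it is represented over $F$ by an element of $W_\pf$.
\end{lem}

\begin{proof}
The N\'eron model has connected fibers, so $H^1(F/K_\pf,E(F))=0$ \cite[I.3.8]{Mil}. It is therefore enough to determine the image of $E(F)$.

The points of the special fiber over $\overline{\Fb}_q$ form a nonzero $2$-divisible group. So each class in $E(F)/2E(F)$ contains a point with $X,Y\in\Oc$. For such a point $u=(X+a_2)/a_1^2$. Put $x_1=a_1^6x$ and $y_1=a_1^6y$. Then \eqref{eq:kummer} reads
\[
\Delta\omega=(x_1+y_1)(dy_1+x_1\,du)+x_1u\,dx_1 .
\]
By \eqref{eq:subst} we have $x_1=a_1^3(a_1X+a_3)$ and $y_1\equiv a_3^2\pmod{a_1^2}$. Also $dx_1,dy_1\in a_1^2\Omega$ and $du\in a_1^{-2}\Omega$. Hence $\Delta\omega\equiv a_1^3a_3^3\,du\pmod{a_1^2\Omega}$, and $(u,\omega)\in W_\pf$.

Conversely, take $(u,\omega)\in W_\pf$. If $\pf\mid a_1$, put $X=a_1^2u+a_2$. Then $a_1X+a_3$ is a unit, so $X$ is the abscissa of an integral point, and we subtract the pair of that point. If $\pf\nmid a_1$, write $u=\wp z$ with $z\in\Oc$ and subtract $\partial z$. In both cases we reduce to $u=0$, so that $\omega=\dlog c$.

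After adding $\partial1$ if necessary when $\pf=P$, we may take $c$ to be a unit with $dc\in a_1^2\Omega$. Write $c=c_0^2+\pi c_1^2$ for a uniformizer $\pi$. Then $a_1\mid c_1$. Up to the square of a unit we therefore have $c=a_1^2X'+a_3^2$ with $X'\in\Oc$. Since $c$ is a unit, $X'$ is the abscissa of an integral point on the Frobenius twist of \eqref{eq:weier}. In the normal form this point has abscissa $c/a_1^6$. Its image under $V$ has Kummer class $(0,\dlog c)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:redei}]
\textbf{Step 1: global representatives.} Let $(u,\omega)\in Z(K)$ represent a Selmer class. For each $\pf$ there is $z_\pf$ with $(u,\omega)+\partial z_\pf\in W_\pf$. It is unique modulo $a_1^{-1}\Oc$, so it may be chosen in $K_\pf$, and it may be taken to be zero for almost all $\pf$. Since $H^1(\Pb^1,\Oc(D))=0$, a single $z\in K$ works at every place. Thus
\[
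\Sel_2(E)=W/\partial L_1,\qquad W=Z(K)\cap\bigcap_\pf W_\pf .
\]
If $(0,\omega)\in W$, then $\omega$ is logarithmic with no pole outside $P$, so $\omega\in\Fb_2\theta$. Therefore $(u,\omega)\mapsto u$ embeds $\Sel_2(E)$ in $\Uc$.

\textbf{Step 2: the image.} Let $(u,\omega)\in W$, and let $\rho\in\Fb_P$ be the residue of $\omega$ at $P$. The Cartier operator takes square roots of residues, so $\wp\rho=u(P)$. The residue theorem for $v\omega$ gives
\begin{equation}\label{eq:serre}
\Tr_{\Fb_P/\Fb_q}(v(P)\rho)=\res_D(\gamma v\,du)\qquad\text{for all }v\in L_2 .
\end{equation}
Both sides are $\Fb_q$-linear in $v$, so \eqref{eq:serre} is equivalent to $\langle u,\cdot\rangle=0$. In particular $\langle\wp L_1,\cdot\rangle=0$.

Conversely, assume \eqref{eq:serre} with $u\in L_2$ and $\rho=\rho_u$. Since $H^1(\Omega(-2D))$ is dual to $L_2$, there is $\omega\in H^0(\Omega(P))$ with residue $\rho$ and with $\omega\equiv\gamma\,du$ along $2D$. The form $\mathcal C\omega+\omega+\mathcal C(u\theta)$ is then regular on $\Pb^1$, and hence zero. So $(u,\omega)\in W$.

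\textbf{Step 3: alternation.} Put $u_i=u(P)^{2^i}$ for $0\le i<[\Fb_P:\Fb_2]$. We have $\rho_u^{2^i}=\rho_u+\sum_{j<i}u_j$. Together with \eqref{eq:split} this gives
\[
\Tr_{\Fb_P/\Fb_2}(u(P)\rho_u)=\sum_{j<i}u_ju_i=\Tr_{\Fb_q/\Fb_2}(e_2),
\]
where $e_2$ is the second elementary symmetric function of the values of $u$ at the roots of $\Delta$. It suffices to prove that $e_2=\res_D(\gamma u\,du)$.

Extend scalars to $\overline{\Fb}_q$, and choose $t$ so that $a_1\Delta$ does not vanish at $\infty$. Lift the forms $a_1,a_3,b_8$ and $a_1^2u$ to the Witt vectors, and lift $\Delta$ by \eqref{eq:disc2}. Then
\[
\beta=(a_3/a_1^3)^4(1+g),\qquad g=a_1^3/a_3+a_1^4b_8/a_3^4 .
\]
The functional $\res_D$ preserves $2$-integrality of the forms below, because $a_3\Delta$ is a unit modulo $a_1$. The form $u^2g\,dg$ is regular along $D$. Summing over the roots $z$ of $\Delta$, we obtain
\[
\sum_z u(z)^2=-\res_D(u^2\dlog\beta)\equiv-\res_D(u^2\,dg)=2\res_D(gu\,du)\pmod4 .
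\]
Now $2e_2=(\sum u(z))^2-\sum u(z)^2$, and $\sum u(z)$ is even by \eqref{eq:split}. Back in characteristic $2$ this gives $e_2=\res_D(gu\,du)$. There $(g-\gamma)u\,du$ is regular along $D$, which proves the claim.

The pairing is thus alternating, hence symmetric, and Step 2 shows that it descends to $\Uc$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:selmer}}
Let $k\in\{1,2\}$. Proposition~\ref{prop:redei} gives
\begin{equation}\label{eq:moment}
|\Sel_2(E)|^k=2^{-kN}\sum_{u_1,v_1,\dots,u_k,v_k\in\Uc}(-1)^{\sum_i\langle u_i,v_i\rangle}.
\end{equation}
The space $\Uc$ depends only on $a_1$. The residue in \eqref{eq:pairing} depends on $a_3$ only through $a_3|_D$. So \eqref{eq:moment} is a function of $(a_1,\Delta)$. By the proof of Proposition~\ref{prop:AP}, we may average it over these pairs. Fix $a_1$, and put $\xi=\sum u_i\wedge v_i\in\bigwedge^2\Uc$.

A term with $\xi=0$ equals $1$ for every alternating form. Any other term has mean zero over all alternating forms. So the terms with $\xi=0$ contribute the $k$th moment of the size of the radical of a uniformly random alternating form on $\Fb_2^N$. A nonzero vector lies in that radical with probability $2^{1-N}$, and two independent vectors do so with probability $2^{3-2N}$. Since $2^N=2q^n$, the two moments are
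\begin{gather*}
1+(2^N-1)2^{1-N}=3-q^{-n},\\
1+3(2^N-1)2^{1-N}+(2^N-1)(2^N-2)2^{3-2N}=15+O(q^{-n}).
\end{gather*}

Now let $\xi\ne0$, and choose representatives in $L_2$. For $u,v\in L_2$, consider the four solutions $(\lambda,\nu)$ of
\[
\wp\lambda=u,\qquad\wp\nu=\lambda v .
\]
Let $R_{u,v}$ be the two-dimensional Galois representation on the functions of these solutions that are odd under $\nu\mapsto\nu+1$. It is unramified outside $D$. Its conductor has degree $O(n)$, because $a_1\lambda$ and $a_1^2\nu$ are integral. By \eqref{eq:split},
\[
\tr R_{u,v}(\Frob_P)=2\,(-1)^{\Tr_{\Fb_P/\Fb_2}(v(P)\rho_u)}.
\]

The Galois group acts on $R_{u,v}$ by signed permutation matrices. View $u$ and $v$ as Artin--Schreier characters. The permutation is given by $u$. The product of the signs is given by $v$, since $\wp(\nu+\nu')=v$ for solutions lying over $\lambda$ and $\lambda+1$. A commutator $[\sigma,\tau]$ therefore acts by $(-1)^{u(\sigma)v(\tau)+u(\tau)v(\sigma)}$. On $R=\bigotimes_iR_{u_i,v_i}$ it acts by $(-1)^{\xi(\sigma,\tau)}$. As $\Uc$ injects into $K/\wp K$, some commutator acts by $-1$.

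Apply Lemma~\ref{lem:weil}(2), with $\varphi$ supported on $S(a_1)$ and equal there to the sign coming from the residues in \eqref{eq:pairing}. The sum of our term over $\Delta$ is $O(q^{13n/2})$. There are $2^{2kN}$ terms in \eqref{eq:moment} and $O(q^n)$ forms $a_1$. So the terms with $\xi\neq0$ contribute $O(q^{(k+15/2)n})$ in total. Dividing by the number of pairs $(a_1,\Delta)$, which has order $q^{10n}/n$, proves the theorem.\qed

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
Ranks are $O(n)$, so by Lemma~\ref{lem:powers} we may restrict to $\Pc_n^*$. The rank is at most $s=\dim\Sel_2(E)$, and $s\equiv fn+1\pmod 2$ by Proposition~\ref{prop:redei}. We average the inequalities
\begin{align*}
s&\le\tfrac23(2^s-1),&\mathbf 1_{s=0}&\ge\tfrac13(4-2^s)&&(s\text{ even}),\\
s&\le\tfrac13(2^s+1),&\mathbf 1_{s=1}&\ge\tfrac16(8-2^s)&&(s\text{ odd}).
\end{align*}
If $s=0$, the $2$-primary part of the Tate--Shafarevich group vanishes. Finiteness of one primary part implies the Birch and Swinnerton-Dyer conjecture \cite{KT}.
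\end{proof}

\section{Point count in characteristic at least $5$}\label{sec:large}

In this section $p\ge5$, $n$ is large and $\delta=\lfloor n/100\rfloor$. We first isolate a criterion for cancellation. We then apply it to two sums over
\[
\Ac=\{(A,B)\in H_{4n}\times H_{6n}:\deg(B^2-A^3)=12n\},\qquad|\Ac|=(q^2-q)q^{10n}.
\]
Sheaves have $\overline{\Qb}_\ell$-coefficients, and geometric constructions take place over $\overline{\Fb}_q$.

\begin{lem}\label{lem:lef}
Let $j:U\to\Pb^m$ be the complement of a hypersurface, and let $\Lc$ be a self-dual lisse sheaf on $U$. Suppose that the stalks of $Rj_*\Lc$ vanish in degrees at most $\delta$ along a linear subspace $\Pi$ of dimension at least $\delta$. Then $H^i_c(U,\Lc)=0$ for $i\ge2m-\delta$.
\end{lem}

\begin{proof}
The complex $Rj_*\Lc[m]$ is perverse. By Artin vanishing, $Rj_*\Lc$ has no compactly supported cohomology below degree $m$ on an affine open set \cite[4.1]{BBD}. The complement of $\Pi$ is a union of at most $m-\delta$ affine open sets. By the Mayer--Vietoris sequence, $H^i_c(\Pb^m\setminus\Pi,Rj_*\Lc)=0$ for $i\le\delta$. The hypothesis gives the same vanishing on $\Pi$. So $H^i(U,\Lc)=0$ for $i\le\delta$, and Poincar\'e duality concludes.
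\end{proof}

\begin{defn}
A \emph{factor} consists of a scheme $X$ of finite type over the affine line with coordinate $c$, a point $x$ above $c=0$, and a lisse sheaf on an open subset of $\{c\ne0\}$. Its \emph{Milnor fiber} is the geometric generic fiber of $c$ on the strict henselization of $X$ at $x$. The factor is \emph{vanishing} if the sheaf has no nonzero section on the part of the Milnor fiber where it is defined.
\end{defn}

\begin{lem}\label{lem:kunneth}
Consider finitely many factors, $r$ of which are vanishing. On their fiber product over the line, the derived direct image of the external tensor product of their sheaves has stalk in degrees at least $r$ at the marked point.
\end{lem}

\begin{proof}
The stalk is the cohomology of the inertia group at $c=0$, with coefficients in the nearby cycles of the direct image on the generic fiber. Direct images over a field commute with external products. So do nearby cycles, by Gabber's theorem \cite[Th\'eor\`eme 4.7]{Ill}. Each factor contributes a complex in nonnegative degrees, and a vanishing factor contributes one in positive degrees.
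\end{proof}

\begin{lem}\label{lem:betti}
In Lemma~\ref{lem:lef}, suppose that $U$ and $\Lc$ are defined over $\Fb_q$ and that $\Lc$ has finite arithmetic monodromy. Let $S_s$ be the sum of its traces over $U(\Fb_{q^s})$. Suppose that, up to a fixed sign,
\[
S_s=\sum_{X(\Fb_{q^s})}\chi(\det\mathsf M)\qquad(s\ge1),
\]
where $\chi$ is the quadratic character of $\Fb_{q^s}$. Here $X$ is defined over $\Fb_q$ by $O(n)$ equations in $O(n)$ variables, and $\mathsf M$ is a symmetric polynomial matrix over $\Fb_q$ of size $O(n)$. All degrees are $O(1)$, and these implied constants are absolute. Then $|S_1|\le C_0^nq^{m-\delta/2}$ for an absolute constant $C_0$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:lef} and Deligne's theorem \cite{Del}, we have $S_s=\sum\pm\kappa_i^s$ with $|\kappa_i|\le q^{m-\delta/2}$. In our applications, and in the statement, $\det\mathsf M$ is understood to be invertible on $X$. Then $\chi(\det\mathsf M)$ equals $\sum_y\psi(y^T\mathsf My)$ divided by a fixed power of the Gauss sum, where $\psi$ is a nontrivial additive character.

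By \cite[Theorem 12]{Katz}, an additive character sum of bounded degree, on a variety given by $a$ equations of bounded degree in $b$ variables, has total Betti number $\exp(O(a+b))$. With the Hasse--Davenport relation, this expresses $S_s$ as a signed sum of at most $C_0^n$ $s$th powers. Such an expression is unique after cancellation, so at most $C_0^n$ of the $\kappa_i$ survive.
\end{proof}

We will check the last hypothesis as follows. A polynomial $G$ is squarefree of exact degree $k$ when its leading coefficient $g_k$ is invertible and $G_1G+G_2G'=1$, with $\deg G_1<k-1$ and $\deg G_2<k$. The auxiliary unknowns $g_k^{-1},G_1,G_2$ are unique. For $\deg H\le k$, the B\'ezout matrix of $G$ and $H$ is symmetric and bilinear in $G,H$. Its determinant is $\pm g_k^k\prod_{G(z)=0}H(z)$. So quadratic characters of discriminants and resultants have the required form, and products are handled by block sums.

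We fix $C_0$ large enough for the two applications below, put $q_0=C_0^{400}$, and assume $q\ge q_0$. Lemma~\ref{lem:betti} then gives $S_1\ll q^{m-n/400}$.

\subsection{The M\"obius function}

The \emph{powerful part} of a polynomial is the product of its prime power factors of exponent at least $2$.

\begin{prop}\label{prop:mobius}
Let $0\ne A\in H_{4n}$ and $B_0\in H_{6n}$. Let $e$ be a monic divisor of $B_0^2-A^3$ with $\deg e\le 11n/2$, whose powerful part has degree at most $n/100$. Put $M=6n-\deg e$. Then
\[
\sum_{\substack{B\equiv B_0\ (\mathrm{mod}\ e)\\(A,B)\in\Ac}}\mu\Bigl(\frac{B^2-A^3}e\Bigr)\ll q^{M-n/400}.
\]
\end{prop}

\begin{proof}
For $(c,C)\in\Ab^1\times H_M$, consider the form
\[
G_{c,C}=\frac{(cB_0+eC)^2-c^2A^3}{e}=c^2\,\frac{B_0^2-A^3}e+2cB_0C+eC^2
\]
of degree $k=12n-\deg e$. Let $U\subset\Pb^{M+1}$ be the locus where $c\ne0$ and where $G_{c,C}$ is squarefree and nonzero at $\infty$. We may assume that $U$ is nonempty. Let $\Lc$ be the sign of the permutation sheaf of the roots. Its trace function is $(-1)^k\mu(G)=\chi(\disc G)$. By Lemma~\ref{lem:betti}, it suffices to verify the hypothesis of Lemma~\ref{lem:lef}.

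Choose a squarefree form $D_1$ of degree $\lfloor(M-\delta)/2\rfloor$, with no zero at $\infty$ or at a zero of $eA$. Let
\[
\Pi=\{[0:D_1^2C_1]\},\qquad\deg C_1=M-2\deg D_1\in\{\delta,\delta+1\}.
\]
Fix a point $x$ of the affine cone over $\Pi$. By smooth base change we may compute the stalk on the cone. Let $z_1,\dots,z_r$ be the zeros of $D_1$ that are not zeros of $C_1$. Since $M\ge n/2$, we have $\delta<r\le M/2$.

The divisor of $G_x=eD_1^4C_1^2$ is the disjoint sum of the divisors $4z_i$, of simple finite points, and of a divisor $Q_0$ with $\deg Q_0\le n/100+6(\delta+1)\le M/2$. \'Etale locally at $x$, the divisor of $G_{c,C}$ splits accordingly. The simple points affect neither $U$ nor $\Lc$.

\textbf{The factor at $z_i$.} Near $z_i$ put $\phi=(cB_0+eC)/A^{3/2}$, so that $G_{c,C}$ is a unit times $\phi^2-c^2$. At $x$ the function $\phi$ has a double zero at $z_i$. \'Etale locally we may therefore write $\phi=\sigma^2+\tau_i$, where $\sigma$ is a relative coordinate and the critical value $\tau_i$ is a function of $(c,C)$. The derivative of $\tau_i$ at $x$ in the $C$-direction is a nonzero multiple of $C\mapsto C(z_i)$.

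The four roots near $z_i$ are those of $(\sigma^2+\tau_i-c)(\sigma^2+\tau_i+c)$. Their sign sheaf is pulled back from the open set $c(\tau^2-c^2)\ne0$ of the $(c,\tau)$-plane. It is ramified along $\tau=c$, so this factor is vanishing.

\textbf{The factor at $Q_0$.} Let $Y$ parametrize the triples $(c,Q,\overline C)$, where $Q$ is an effective divisor of degree $\deg Q_0$, where $\overline C\in H^0(Q,\Oc(M))$, and where $G_{c,\overline C}=0$ on $Q$. We give $Y$ the sign sheaf of $Q$, on the open set where $c\neq0$ and $Q$ is reduced and avoids $\infty$.

\textbf{Independence.} Let $\widehat Y$ parametrize the triples $(c,C,Q)$ with $G_{c,C}|_Q=0$. It is \'etale over $\Ab^1\times H_M$ at $(x,Q_0)$, because $Q_0$ is disjoint from its residual divisor. It is also an affine bundle over $Y$, with fiber modeled on $H^0(\Oc(M)(-Q))$. Since $r+\deg Q_0\le M$, the evaluations at the $z_i$ are independent on $H^0(\Oc(M)(-Q_0))$. So the map
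\[
\widehat Y\longrightarrow Y\times\Ab^r
\]
given by $\tau_1,\dots,\tau_r$ is smooth at $(x,Q_0)$. Near this point, $(U,\Lc)$ is the pullback of the product of our factors. By smooth base change and Lemma~\ref{lem:kunneth}, the stalk at $x$ lies in degrees at least $r>\delta$.
\end{proof}

\subsection{The root number}

\begin{prop}\label{prop:twist}
If $A\in H_{4n}$ has at least $2\delta+1$ simple finite zeros, then
\[
\sum_{\substack{B\in H_{6n}\\ B^2-A^3\ \mathrm{irreducible\ in}\ H_{12n}}}\chi(\Res(A,B))\ll nq^{6n-n/400}.
\]
\end{prop}

\begin{proof}
Let $U\subset\Pb^{6n+1}$ be the locus of $[c:B]$ where $c\ne0$ and where $B^2-c^2A^3$ is squarefree and nonzero at $\infty$. Let $\mathcal V$ be the permutation sheaf of the roots, and put
\[
\Lc_r={\textstyle\bigwedge^r}\mathcal V\otimes\Lc_\chi(\Res(A,B)),
\]
where $\Lc_\chi$ is the quadratic Kummer sheaf. For $\Delta=B^2-A^3$ on $U$, the trace on $\bigwedge^r\mathcal V$ is the sum of $\chi(\disc d)=(-1)^r\mu(d)$ over the monic divisors $d$ of degree $r$. The von Mangoldt function satisfies
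\begin{equation}\label{eq:conv}
\Lambda(\Delta)=-\sum_{d\mid\Delta}\mu(d)\deg d .
\end{equation}
So it suffices to bound the sum of the traces of each $\Lc_r$ by $O(q^{6n-n/400})$. Lemma~\ref{lem:betti} applies, with the coefficients of $d$ and $\Delta/d$ as further variables, because $\Res(\Delta,B)=\Res(A,B)^3$. It remains to find $\Pi$.

Let $D_1$ be the product of $2\delta+1$ simple finite linear factors of $A$. Let $D_2$ be squarefree of degree $6n-5\delta-2$, prime to $A$ and nonzero at $\infty$. Take $\Pi=\{[0:D_1^2D_2C_1]\}$ with $\deg C_1=\delta$, and fix a point $x=(0,B_0)$ of the cone over it. At a zero of $D_2$ outside $C_1$, the two roots $B=\pm cA^{3/2}$ are \'etale over the base and meet only when $c=0$. They contribute a constant summand to $\mathcal V$.

For each zero $z$ of $D_1C_1$, let $Y_z$ parametrize the triples $(c,Q,\overline B)$, where
\[
\deg Q=2\ord_zB_0,\qquad\overline B\in H^0(Q+z,\Oc(6n)),\qquad\overline B{}^2=c^2A^3\ \text{ on }Q .
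\]
The divisors $Q+z$ have total degree at most $3(6\delta+2)\le6n$. As in the preceding proof, an \'etale neighborhood of $x$ is therefore smooth over the fiber product of the $Y_z$. In particular, each $Y_z$ is smooth over the line at its marked point, and its Milnor fiber is irreducible. Near $x$, the sheaf $\Lc_r$ is a direct sum of external products of sheaves
\begin{equation}\label{eq:localsheaf}
{\textstyle\bigwedge^{r_z}}\mathcal V_z\otimes\Lc_\chi(\overline B(z))^{\otimes\ord_zA},
\end{equation}
where $\mathcal V_z$ is the permutation sheaf of $Q$. At least $\delta+1$ zeros $z$ of $D_1$ are not zeros of $C_1$. By Lemma~\ref{lem:kunneth}, it suffices to show that \eqref{eq:localsheaf} is vanishing for such $z$ and for every $r_z$.

Here $\ord_zA=1$ and $\ord_zB_0=2$, so $\sigma=B_0^2/A^3$ is a uniformizer at $z$. The family $\overline B=B_0\sigma^{-2}(\sigma^2+b_1\sigma+b_0)$ maps the germ of $(c,b_1,b_0)$-space at the origin to $Y_z$. In this family $Q$ is defined by $(\sigma^2+b_1\sigma+b_0)^2=c^2\sigma^3$. Its points are the squares of the roots of
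\[
u^4-cu^3+b_1u^2+b_0 .
\]
Let $\Gamma\subset S_4\times\{\pm1\}$ be the monodromy group of these roots and of $\sqrt{b_0}$ on the Milnor fiber of this family. The cover given by one root is a smooth germ, with coordinates $(c,b_1,u)$. So $\Gamma$ is transitive on the roots.

Inertia along $b_0=0$ gives an element $(\iota,-1)\in\Gamma$ with $\iota$ a transposition. Another branch divisor consists of the polynomials
\[
(u-a)^2\bigl(u^2+(2a-c)u+a^2-ca/2\bigr).
\]
Generically these have exactly one double root and have $b_0\ne0$. This gives $(\iota',1)\in\Gamma$ with $\iota'$ a transposition. Any two transpositions in a transitive subgroup of $S_4$ are conjugate in that subgroup. Hence $(1,-1)\in\Gamma$. This element acts on \eqref{eq:localsheaf} by $-1$, so the factor is vanishing.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:count} and~\ref{thm:root} for $p\ge5$}
We sum \eqref{eq:conv} over $\Ac$, and write $|d|=q^{\deg d}$.

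\textbf{Step 1: divisors with $\deg d\le13n/2$.} For squarefree $d$, the solutions of $B^2\equiv A^3\pmod d$ are parametrized bijectively by $(z^2,z^3)$. Let $\psi$ be the standard additive character of $\Fb_q((1/t))$. Weil's bound gives
\[
\sum_{z\bmod d}\psi\Bigl(\frac{h_1z^2+h_2z^3}d\Bigr)\ll q^{\varepsilon n}|d|^{1/2}|\gcd(h_1,h_2,d)|^{1/2}.
\]
Fix the coefficients of $t^{4n}$ in $A$ and of $t^{6n}$ in $B$, and apply Poisson summation modulo $d$ to the other coefficients. The frequencies that occur satisfy $\deg h_1<\deg d-4n$ and $\deg h_2<\deg d-6n$. The zero frequency gives the main term, and the gcd averages to $O(q^{\varepsilon n})$ over the others. Thus $d$ divides $\Delta$ for $|\Ac|/|d|+r_d$ elements of $\Ac$, where $r_d=0$ if $\deg d\le4n$, and otherwise
\[
r_d\ll q^{\varepsilon n}\bigl(q^{6n}|d|^{-1/2}+|d|^{1/2}\bigr).
\]
The sum of these errors is $O(q^{(39/4+\varepsilon)n})$. From $\sum\mu(d)T^{\deg d}=1-qT$ we get $-\sum\mu(d)\deg d/|d|=1$. So this range contributes $|\Ac|+O(q^{(39/4+\varepsilon)n})$.

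\textbf{Step 2: the remaining divisors.} We pass to the complementary monic divisor $e$, which has degree less than $11n/2$. We must bound
\[
\sum_e(12n-\deg e)\sum_{(A,B)\in\Ac,\ e\mid\Delta}\mu(\Delta/e).
\]
By the divisor bound, each pair $(A,B)$ contributes $O(q^{\varepsilon n})$. In particular we may discard $A=0$.

If the powerful part of $e$ has degree more than $n/100$, then $g^2\mid\Delta$ for some $g$ with $n/300<\deg g<3n$. For given $A$, the number of roots $B$ modulo $g^2$ is
\[
\ll q^{\varepsilon n}|\gcd(A^3,g^2)|^{1/2}\le q^{\varepsilon n}|\gcd(A,g)|\,|g|^{1/3}.
\]
Summing over $A\ne0$ and over $g$, these terms contribute
\[
\ll q^{(10+\varepsilon)n}\sum_{\deg g>n/300}|g|^{-5/3}\ll q^{(10+\varepsilon-\frac1{450})n}.
\]

For the other $e$, Proposition~\ref{prop:mobius} saves a factor $q^{n/400}$ on the size of each progression $B\equiv B_0\pmod e$. These sizes add up to at most the number of triples $(A,B,e)$ with $(A,B)\in H_{4n}\times H_{6n}$ and $e\mid\Delta$. That number is $O(q^{(10+\varepsilon)n})$, since only $O(q^{2n})$ pairs have $\Delta=0$. Altogether,
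\[
\sum_{\Ac}\Lambda(\Delta)=(q^2-q)q^{10n}+O\bigl(q^{(10-\frac1{500})n}\bigr).
\]
We remove proper prime powers by Lemma~\ref{lem:powers}, and divide by $12n$ and by $(q-1)/2$. This proves Theorem~\ref{thm:count}.

\textbf{Step 3: root numbers.} Let $\Delta$ be irreducible. The node has abscissa $x_0=B/A$, where $x_0^2=A$, and its tangent slopes are the square roots of $3x_0$. Hence
\[
w(E)=-\chi(\Res(\Delta,3B))=-\chi(\Res(A,B)).
\]
Only $O(q^{3n})$ forms $A$ have at most $2\delta$ simple finite zeros. We apply Proposition~\ref{prop:twist} to the others. With Lemma~\ref{lem:powers}, this proves Theorem~\ref{thm:root}.\qed

\section{Counting curves of prime conductor over global fields by $\Delta$}

In this section we compare our count with that of \cite{HP}. Give a curve of height $n$ the discriminant norm $q^{12n}$. Let $\mathcal Z^{\mathrm{pr}}_{\Fb_q(t)}(\Bc)$ be the number of curves of prime conductor with discriminant norm at most $\Bc$. Summing Theorem~\ref{thm:count} over the height gives the following.

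\begin{cor}[Count by discriminant]
Let $p\le3$ or $q\ge q_0$. As $\Bc\to\infty$ through the powers of $q^{12}$,
\[
\mathcal Z^{\mathrm{pr}}_{\Fb_q(t)}(\Bc)\sim\frac{2q^{11}}{q^{10}-1}\cdot\frac{\Bc^{5/6}}{\log_q\Bc}.
\]
\end{cor}

For $p\ge5$ there are $2(q^{10n+1}-q^{10n-1})$ semistable curves of height $n$ \cite{HP}. So for $q\ge q_0$ the proportion with prime conductor is asymptotic to $\frac{q^2}{q^2-1}\cdot\frac1{12n}$. The order of growth $\Bc^{5/6}/\log\Bc$ is the one that the heuristic of \cite{BM} suggests over $\Qb$. Our proofs depend on the function field setting and give no result over $\Qb$.

\end{document}
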